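\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\numberwithin{thm}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Scattering for 3D NLKG at the critical regularity]{Scattering at the critical regularity for nonlinear Klein-Gordon equations in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing Klein-Gordon equation in 3D with a power $4<p<5$ is globally well-posed and scatters for all data in the scaling-critical Sobolev space. No symmetry, smallness or a priori bound is assumed. We also prove global well-posedness of the corresponding wave equation for all data in its critical space. Both results follow from an almost conservation law that holds uniformly in time. It rests on two estimates. The first bounds a free wave on the level sets of a nonlinear wave in terms of energy flux. The second counts the regions where the low frequencies concentrate, by showing that the logarithmic potential of the Euclidean trace of the stress-energy tensor is an almost convex function on spacetime.
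\end{abstract}

\maketitle

\section{Introduction and Theorem}

This paper is about the Cauchy problem on $\R^3$ for the defocusing Klein-Gordon equation
\begin{equation}\label{KG}
\partial_{tt}u-\Delta u+u=-|u|^{p-1}u
\end{equation}
and for its massless version
\begin{equation}\label{NLW}
\partial_{tt}u-\Delta u=-|u|^{p-1}u .
\end{equation}
The unknown is real or complex, and we write $u[t]:=(u(t),\partial_tu(t))$. Equation \eqref{NLW} is invariant under
\begin{equation}\label{scal}
u(t,x)\mapsto N^{-\frac2{p-1}}u(t/N,x/N),
\end{equation}
and so are the norms of $L^{2(p-1)}_{t,x}$ and of $\dot H^{s_c}\times\dot H^{s_c-1}$, where
\[
s_c:=\frac32-\frac2{p-1}.
\]
Let $3<p<5$, so that $\frac12<s_c<1$. Both equations are locally well-posed at the regularity $s_c$ \cite{LS}, and \eqref{NLW} is ill-posed below it \cite{CCT}. One expects all these local solutions to be global and to scatter. The difficulty is that their energy may be infinite and that no conserved quantity controls the critical norm.

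Finite-energy solutions of \eqref{KG} scatter \cite{Bre,GV2,Nak}. Below the energy norm, global existence was proved for $s$ above various thresholds larger than $s_c$: see \cite{KPV,GP,BC,Roy1} for wave equations and \cite{MZF} for \eqref{KG}. Roy \cite{Roy2} proved scattering for \eqref{KG} with radial data and $s$ close to $1$. Kwon and Roy \cite{KR} treated general data of size $A$ for $s>\tilde s(A,p)$, where $1-\tilde s$ is the reciprocal of a tower of exponentials whose height is a power of $A$.

At the critical regularity, Dodson \cite{D1,D2} proved global existence and scattering for \eqref{NLW} with radial data. For general data, Dodson, Lawrie, Mendelson and Murphy \cite{DLMM} proved this under the assumption that the critical norm stays bounded, and they record the unconditional statement as a conjecture. For the cubic Schr\"odinger equation in 3D, Su and Zhao \cite{SZ} recently reached all $s>s_c$ without symmetry.

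We reach the critical regularity, for general data, in the upper half of the range $3<p<5$.

\begin{thm}\label{T1}
Let $4<p<5$, $s_c\le s<1$ and $u[0]\in H^s\times H^{s-1}$. Then the solution of \eqref{KG} is global, it belongs to $L^{2(p-1)}(\R^{1+3})$, and there are free Klein-Gordon waves $u_\pm$ with
\[
\lim_{t\to\pm\infty}\|u[t]-u_\pm[t]\|_{H^s\times H^{s-1}}=0 .
\]
If $s>s_c$ and $\|u[0]\|_{H^s\times H^{s-1}}\le A$, then
\begin{equation}\label{poly}
\|u\|_{L^{2(p-1)}(\R^{1+3})}\le C(p,s)(1+A)^{\frac{15}{s-s_c}}.
\end{equation}
\end{thm}

\begin{thm}\label{T2}
Let $4<p<5$ and $u[0]\in\dot H^{s_c}\times\dot H^{s_c-1}$. Then the solution of \eqref{NLW} is global.
\end{thm}

\begin{rem}
The proof uses $p>4$ in several places, and we make no claim for $3<p\le4$. We do not prove scattering for \eqref{NLW}. For $s=s_c$ our bound on the spacetime norm depends on the frequency profile of the data, and not only on its norm.
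\end{rem}

\section{Notation}

\subsection{General notation}
Throughout, $4<p<5$, and implicit constants depend only on $p$ unless a dependence on $s$ is evident. We identify $\mathbb C$ with $\R^2$ and denote the real inner product by a dot. Let $\Box:=\partial_{tt}-\Delta$ and $F(u):=|u|^{p-1}u$. The map \eqref{scal} turns \eqref{KG} into
\begin{equation}\label{KGm}
\Box u+m^2u+F(u)=0
\end{equation}
with $m=1/N$. Unless stated otherwise, $m\le2^{-10}$ is a positive dyadic number. \emph{No constant depends on $m$.} The energy is
\[
E(u):=\int\tfrac12|\partial_tu|^2+\tfrac12|\nabla u|^2+\tfrac12m^2|u|^2+\tfrac1{p+1}|u|^{p+1}\,dx .
\]
We put $\langle D\rangle_m:=(m^2-\Delta)^{1/2}$ and $\|f[t]\|_{\mathcal H^s}:=\|\langle D\rangle_m^sf(t)\|_2+\|\langle D\rangle_m^{s-1}\partial_tf(t)\|_2$.

Let $\sigma:=\frac{5-p}{p-1}\in(0,\frac13)$. Since $p>4$, we can fix $\theta$ with
\begin{equation}\label{theta}
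\frac{5-p}{p-3}<\theta<3\sigma ,
\end{equation}
and then $\delta>0$ with
\begin{equation}\label{delta}
\delta<\min\Big(\frac1{10},\,1-s_c,\,\frac{p-4}2\Big),\qquad(1+\theta)(p-3-3\delta)\ge2+4\delta .
\end{equation}

Points of $\R^4$ are written $z=(t,x)$, and $B(z,R)$ is a Euclidean ball. We fix three nonnegative kernels of integral one:
\begin{itemize}
\item $\chi(z):=c\langle z\rangle^{-100}$ on $\R^4$, with $\chi_R:=R^{-4}\chi(\cdot/R)$;
\item a Schwartz function $k$ on $\R^4$, with $k\gtrsim1$ on $B(0,1)$ and $\hat k$ supported in $B(0,\frac1{100})$;
\item a function $\phi\sim\langle x\rangle^{-100}$ on $\R^3$, with $\hat\phi$ supported in the unit ball, and $\phi_K:=K^3\phi(K\cdot)$.
\end{itemize}

\subsection{The Paley-Littlewood decomposition}
Let $\psi$ be a smooth radial cutoff, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Let $P_{\le M}:=\psi(D/M)$ and $P_{>M}:=1-P_{\le M}$. Frequencies $K,M$ are dyadic and at least $m$. We set $P_M:=P_{\le M}-P_{\le M/2}$, with the convention $P_{\le m/2}:=0$. We write $f_M:=P_Mf$, $f_{\le M}:=P_{\le M}f$ and $\mathbf f_M:=(f_M,M^{-1}\partial_tf_M)$.

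\subsection{The norms}
For $V$ defined on $\R^{1+3}$ let
\begin{align*}
\|V\|_{\mathcal F}:={}&\|V\|_{L^\infty_tL^6_x}+\sup_{t_0,\,|\omega|=1}\|(\omega\wedge\nabla V)(t_0+\omega\cdot x,x)\|_{L^2_x}\\
&+\sup_{\pm,\,t_0,\,x_0}\Big(\|V(t_0\pm|x-x_0|,x)\|_{L^{p+1}_x}+m\|V(t_0\pm|x-x_0|,x)\|_{L^2_x}\Big).
\end{align*}
Let $0<a\le1$. An \emph{$a$-set} is a measurable subset of $\{|V|>a\}$, where $V$ is real, has spatial frequencies $|\xi|\le1$, and satisfies $\|V\|_{\mathcal F}\le1$. Define
\begin{align*}
\|f\|_X&:=\sup\{a^{1+\delta}\|f\|_{L^2(\Omega)}:\ 0<a\le1,\ \Omega\text{ an $a$-set}\},\\
\|G\|_Y&:=\inf\Big\{\sum_ja_j^{-1-\delta}\|G_j\|_{L^2}:\ G=\sum_jG_j,\ G_j=0\text{ outside an $a_j$-set}\Big\}.
\end{align*}
These norms are invariant under translations and monotone in the modulus of the function. Moreover $\int|G||f|\le\|G\|_Y\|f\|_X$, and convolution with an $L^1$ kernel is bounded on $X$. Functions given on a time interval are extended by zero when these norms are taken.

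Let $\mathcal A$ consist of the four pairs $(\infty,2)$, $(p,p)$, $(2(p-1),2(p-1))$ and $(\frac2{s_c},\frac2{1-s_c})$. Let
\[
\|f\|_{Z_M}:=\|\mathbf f_M\|_X+\max_{(q,r)\in\mathcal A}M^{\frac1q+\frac3r-\frac32}\|f_M\|_{L^q_tL^r_x},\qquad
\mathcal N^s:=L_t^{\frac2{1+s}}L_x^{\frac2{2-s}} .
\]

\section{Preliminary Results}

We use the following known facts.

\begin{prop}[\textbf{Strichartz estimates}, see \cite{KT} and {\cite[Proposition 3.1]{KR}}]\label{Str}
Let $q>2$, $2\le r<\infty$ and $\frac1q+\frac1r\le\frac12$. Then
\[
\|e^{\pm it\langle D\rangle_m}P_Mg\|_{L^q_tL^r_x}\lesssim M^{\frac32-\frac1q-\frac3r}\|g\|_2 .
\]
If in addition $s:=\frac32-\frac1q-\frac3r\in(0,1)$, then, also for $m=0$,
\[
\|f\|_{L^q_tL^r_x}+\sup_t\|f[t]\|_{\mathcal H^s}\lesssim\|f[0]\|_{\mathcal H^s}+\|(\Box+m^2)f\|_{\mathcal N^s}.
\]
\end{prop}

The uniformity in $m$ follows by scaling. We also use the Christ-Kiselev lemma \cite{CK}: if $G\mapsto\int\mathcal K(t,t')G(t')\,dt'$ is bounded from $L^{q_1}_t$ to $L^{q_2}_t$ (with values in Banach spaces) and $q_1<q_2$, then it remains bounded when the integral is restricted to $t'<t$.

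\begin{prop}[\textbf{Local theory}, see \cite{LS,GV1}]\label{Loc}
Let $0\le m\le1$.
\begin{enumerate}
\item Data in $\mathcal H^{s_c}$ give a unique maximal solution of \eqref{KGm} that is continuous in $\mathcal H^{s_c}$ and lies in $L^{2(p-1)}_{t,x}\cap L_t^{2/s_c}L_x^{2/(1-s_c)}$ on compact time intervals. In these norms it depends continuously on the data.
\item If its $L^{2(p-1)}_{t,x}$ norm on the maximal forward interval is finite, then this interval is $[0,\infty)$. If moreover $u[0]\in\mathcal H^s$ with $s_c\le s<1$, then $u$ is continuous in $\mathcal H^s$ and scatters in $\mathcal H^s$.
\item Data in $H^1\times L^2$ give global solutions with conserved energy, and $H^2\times H^1$ regularity persists. On bounded time intervals these solutions are stable under small $L^1_tL^2_x$ forcing.
\end{enumerate}
\end{prop}

Parts (1) and (2) follow from Proposition \ref{Str} and the H\"older estimate
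\[
\|F(f)-F(g)\|_{\mathcal N^s}\lesssim\big\||f|+|g|\big\|_{L^{2(p-1)}_{t,x}}^{p-1}\|f-g\|_{L_t^{2/s}L_x^{2/(1-s)}} .
\]

\section{Ideas}

As in the Fourier truncation method and the $I$-method \cite{Bou,CKSTT}, we rescale and write $u=v+w$ with $v=P_{\le1}u$. At time zero, $E(v)$ and the critical norm of $w$ are small. When $s=s_c$ this smallness has no rate in $N$. So the variation of $E(v)$ must be bounded independently of $m$ and of the length of the time interval.

The first obstacle is that $|v|^{p-1}$ acts on $w$ as a potential for an infinite time. The flux of energy through null planes controls the transverse derivatives of $v$. We deduce that a free wave of unit $L^2_x$ norm has $L^2_{t,x}$ norm at most about $a^{-1}$ on $\{|v|>a\}$. The proof uses the plane wave decomposition behind Tataru's null frame spaces \cite{Tat}. Energy flux was used to prove bilinear estimates in \cite{KRT}, and to control the effect of a random free wave in \cite{Bri}.

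The second obstacle is that $F$ has limited smoothness. A part of $v$ at frequency $K\ll1$ is coupled to $w$ with a gain that is only a fixed power of $K$; we use $K^{4-\delta}$. We therefore need a bound on the time during which frequency $K$ behaves nonlinearly, and it must be an explicit and moderate power of $1/K$. The tower-type bounds given by induction on energy, as in \cite{Nak,KR}, are far too large.

The bound comes from the following observation. If $\Theta$ is a symmetric, nonnegative and divergence-free matrix field on $\R^4$, then $\log|z|*\tr\Theta$ is convex. The size of the image of its gradient is controlled by the energy, and hence so is the integral of the determinant of its Hessian. Determinant estimates for such fields go back to Serre \cite{Se1}, who also pointed out that the stress-energy tensor of a wave is not nonnegative \cite{Se2}. However, after averaging at scale $R$, the defocusing potential energy absorbs the negative part up to an error $R^{-\sigma}$. This is enough to keep the gradient injective on the regions that we want to count.

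We combine the two estimates in a long-time Strichartz estimate, in the spirit of Dodson \cite{D0} and of the frequency induction in \cite{SZ}.

\section{Proof of Theorem}

\subsection{Propositions}
The first proposition is linear.

\begin{prop}[\textbf{Level set estimate}]\label{P1}
Let $(\Box+m^2)f=G+H$ on an interval containing $0$. Then
\[
\|f\|_{Z_M}\lesssim\max(M,M^{-1})^\delta\big(\|\mathbf f_M(0)\|_2+M^{-1}\|G\|_Y+M^{-s_c}\|H\|_{\mathcal N^{s_c}}\big).
\]
If $M>m$, the same bound holds when the right-hand side of the equation is $M^4\Delta^{-2}G+H$.
\end{prop}

Now let $u$ solve \eqref{KGm} with data in $H^2\times H^1$. Set
\[
v:=P_{\le1}u,\qquad w:=P_{>1}u,\qquad\mathcal R:=\Box v+m^2v+F(v)=F(v)-P_{\le1}F(u),
\]
\begin{equation}\label{eps0}
\varepsilon_0:=E(v(0))^{1/2}+\|w[0]\|_{H^{s_c}\times H^{s_c-1}} .
\end{equation}
For $J=[-T,T]$ define, with all spacetime norms of $w$ taken on $J$,
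\begin{align*}
\mathcal I(J)&:=\|k*(1_J\,\mathcal R\cdot v)\|_{L^1(\R^4)}+\sum_{\nu=0}^3\|k*(1_J\,\mathcal R\cdot\partial_\nu v)\|_{L^1(\R^4)},\\
W(J)&:=\|w\|_X+\max_{(q,r)\in\mathcal A}\|w\|_{L^q_tL^r_x},\\
\mathcal B(J)&:=\sup_{t\in J}E(v(t))^{1/2}+\mathcal I(J)^{1/2}+W(J).
\end{align*}
For $m\le K\le1$ define, on $J\times\R^3$,
\[
V_K:=\phi_K*(|u_{\le K}|+|u_{\le K/2}|),\qquad u_K^*:=\phi_K*|u_K|,\qquad G_K:=V_K^{p-1}u_K^* .
\]
In the next four propositions we assume that
\begin{equation}\label{boot}
\mathcal B(J)\le\varepsilon,\qquad\varepsilon_0\le\varepsilon,
\end{equation}
where $\varepsilon$ is small enough in terms of $p$. By Bernstein's inequality,
\begin{equation}\label{amp}
V_K\lesssim\varepsilon K^{1/2}.
\end{equation}

\begin{prop}[\textbf{Flux bound}]\label{P2}
For $m\le K\le1$ and $0<a\le1$, the set $\{V_K>a\}$ is an $a$-set.
\end{prop}

\begin{prop}[\textbf{Counting estimate}]\label{P3}
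If $m\le K\le1$ and $a^2\ge K^{1+\theta}$, then
\[
\|u_K^*\|_{L^2(\{V_K>a\})}\lesssim\varepsilon^4K^{-2}a^{-4}\log^5(2/K).
\]
\end{prop}

\begin{prop}[\textbf{Long-time Strichartz estimate}]\label{P4}
On $J$ we have
\[
\|\Delta^2F(v)\|_Y\lesssim\varepsilon^{1+\delta},\qquad W(J)\lesssim\varepsilon_0+\varepsilon^{1+\delta},\qquad\|u\|_{Z_M}\lesssim\varepsilon\max(M^{-5},M^{-1/2}).
\]
\end{prop}

\begin{prop}[\textbf{Almost conservation law}]\label{P5}
We have
\[
\mathcal I(J)+\sup_{t\in J}|E(v(t))-E(v(0))|\lesssim\varepsilon^{2+\delta}.
\]
\end{prop}

\subsection{The proof}\mbox{}

\medskip\noindent\textbf{Global estimates.}
The function $T\mapsto\mathcal B([-T,T])$ is continuous, because $u[t]$ is continuous in $H^2\times H^1$ and $\|f\|_X\le\|f\|_{L^2}$. Its value at $T=0$ is $O(\varepsilon_0)$. By Propositions \ref{P4} and \ref{P5}, \eqref{boot} implies $\mathcal B(J)\lesssim\varepsilon_0+\varepsilon^{1+\delta/2}$. Take $\varepsilon$ to be a large multiple of $\varepsilon_0$. A continuity argument gives $\varepsilon_*=\varepsilon_*(p)>0$ such that, whenever $\varepsilon_0\le\varepsilon_*$,
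\begin{equation}\label{glob}
\sup_{t\in\R}E(v(t))^{1/2}+\|w\|_{L^{2(p-1)}(\R^{1+3})}\lesssim\varepsilon_0,\qquad\|u\|_{L^{2(p-1)}(\R^{1+3})}\lesssim m^{-5}\varepsilon_0 .
\end{equation}
For the last bound we summed the estimates on $\|u\|_{Z_M}$ over $m\le M\le1$.

\medskip\noindent\textbf{Global existence and scattering for \eqref{KG}.}
Let $u[0]\in H^s\times H^{s-1}$ have norm at most $A$. Apply \eqref{scal} with a dyadic $N\ge2^{10}$. We have $\|v\|_{p+1}^{p+1}\le\|v\|_6^2\|v\|_{3(p-1)/2}^{p-1}$ and $\dot H^{s_c}\subset L^{3(p-1)/2}$. So the rescaled data satisfy
\[
\varepsilon_0\lesssim(1+A)^2N^{s_c-1}\|P_{\le N}u[0]\|_{H^1\times L^2}+\|P_{>N}u[0]\|_{H^{s_c}\times H^{s_c-1}} .
\]
The right-hand side tends to zero as $N\to\infty$, by dominated convergence. It is also $O((1+A)^3N^{s_c-s})$. Fix $N$ so that $\varepsilon_0\le\varepsilon_*/2$. If $s>s_c$ we may take $N\le C(p,s)(1+A)^{3/(s-s_c)}$.

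Approximate the rescaled data in $\mathcal H^{s_c}$ by data in $H^2\times H^1$. By \eqref{glob} and Proposition \ref{Loc}(1), $\|u\|_{L^{2(p-1)}_{t,x}}\lesssim N^5$ on every compact subinterval of the maximal interval. Proposition \ref{Loc}(2) and time reversal now give Theorem \ref{T1}, including \eqref{poly}.

\medskip\noindent\textbf{Global existence for \eqref{NLW}.}
By Bernstein's inequality, the first bound in \eqref{glob} gives
\begin{equation}\label{wv}
\|u\|_{L^{2(p-1)}([-T,T]\times\R^3)}\lesssim1+T^{\frac1{2(p-1)}}
\end{equation}
uniformly in $m$. Given $u[0]\in\dot H^{s_c}\times\dot H^{s_c-1}$, rescale as above so that \eqref{eps0}, computed with $m=0$, is at most $\varepsilon_*/4$. Approximate the data by data with Fourier support in an annulus. For each close enough approximation we have $\varepsilon_0\le\varepsilon_*$ for all small $m$.

The term $m^2u$ is $O(mTE(u)^{1/2})$ in $L^1_tL^2_x$. So we may let $m\to0$, by Proposition \ref{Loc}(3), and \eqref{wv} holds for the solutions of \eqref{NLW} with the approximating data. By Proposition \ref{Loc}(1) it holds for $u$ on the part of $[-T,T]$ where $u$ exists. Proposition \ref{Loc}(2) then excludes blow-up in finite time. This proves Theorem \ref{T2}. \qed

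\section{Proof of the level set estimate}

Let $U(t):=e^{it\langle D\rangle_m}$. The group $U(-t)$ is handled by complex conjugation. The proof of Proposition \ref{P1} has three steps.

\medskip\noindent Step 1. \textit{A bilinear estimate.} Let $V$ be as in the definition of an $a$-set. Let $\hat g$ be supported in the support of the symbol of $P_M$, and let $I$ be an interval of length $T\le M/m^2$. We claim that
\begin{equation}\label{bil}
\|V\,U(t)g\|_{L^2(I\times\R^3)}\lesssim L^2\|g\|_2,\qquad L:=2+|\log M|+\log_+T .
\end{equation}
If $M=m$, the left-hand side is at most $T^{1/2}\|U(t)g\|_{L^\infty_tL^3_x}\lesssim(Tm)^{1/2}\|g\|_2$, which is enough.

Let $M>m$ and $I=[0,T]$. On the support of $\hat g$ we have $0\le T(\langle\xi\rangle_m-|\xi|)\le1$. Expanding $e^{it(\langle\xi\rangle_m-|\xi|)}$ in a power series, we may replace $U(t)g$ by $f:=e^{it|D|}g$. After a finite decomposition and a rotation, $\xi/|\xi|$ lies in a spherical square of diameter at most $\frac1{10}$ centered at $e_1$. Then $\xi_1\ge M/3$ on the support of $\hat g$.

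Choose a smooth real function $\mathfrak h$ with $\mathfrak h(r)+\mathfrak h(-r)=1$ and $\mathfrak h(r)=0$ for $r\le-\frac16$. Let $V^+:=\mathfrak h(D_1/M)\psi(D_1)V$. This is the convolution of $V$ with a measure of mass $O(L)$, and $V=2\Re V^+$. So it suffices to estimate $V^+f$, whose frequencies satisfy $\xi_1\ge M/6$.

Subdivide the square dyadically. At level $\vartheta=2^{-j}$ we get cells $\kappa$ of diameter at most $\vartheta$, whose centers $\omega_\kappa$ are $c\vartheta$-separated. Let $\kappa'$ be the parent of $\kappa$. Let $f_\kappa$ and $g_\kappa$ be the sharp Fourier restrictions of $f$ and $g$ to $\xi/|\xi|\in\kappa$. Put $\bar M:=\max(1,M)$ and $Q_\kappa:=\psi(\omega_\kappa\wedge D/(10\bar M\vartheta))$. Since $Q_\kappa V^+=V^+$ at level $1$,
\begin{equation}\label{tel}
V^+f=\sum_{\vartheta_0\le\vartheta<1}\ \sum_{\kappa\text{ of level }\vartheta}\big((Q_{\kappa'}-Q_\kappa)V^+\big)f_\kappa+\sum_{\kappa\text{ of level }\vartheta_0}(Q_\kappa V^+)f_\kappa .
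\end{equation}
A term of level $\vartheta$ has frequencies in $\{|\xi|\ge M/6,\ |\omega_\kappa\wedge\xi|\lesssim\bar M\vartheta\}$. At a fixed level, these sets overlap $O((\bar M/M)^2)$ times.

In polar coordinates, $f_\kappa=\int_\kappa g_\omega(t+\omega\cdot x)\,d\omega$ with $\int_\kappa\|g_\omega\|_{L^2(\R)}^2d\omega\sim M^2\|g_\kappa\|_2^2$. Hence
\begin{equation}\label{pw}
|f_\kappa|^2\lesssim\vartheta^2\int_\kappa|g_\omega(t+\omega\cdot x)|^2d\omega .
\end{equation}
Fix $\omega\in\kappa$. The symbol of $(Q_{\kappa'}-Q_\kappa)P_{\le\bar M}$ is a bump function adapted to a box of size $\bar M\times\bar M\vartheta\times\bar M\vartheta$ with axis $\omega$. It vanishes where $|\omega\wedge\xi|\le\bar M\vartheta$. So $(Q_{\kappa'}-Q_\kappa)V^+$ is the convolution of $\omega\wedge\nabla V$ with a kernel of $L^1$ norm $O(L/(\bar M\vartheta))$. Its $L^2_x$ norm on each plane $t+\omega\cdot x=t_0$ is therefore $O(L/(\bar M\vartheta))$. With \eqref{pw} this gives
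\[
\big\|\big((Q_{\kappa'}-Q_\kappa)V^+\big)f_\kappa\big\|_{L^2}\lesssim L\,(M/\bar M)\|g_\kappa\|_2 .
\]
By the overlap bound, each level in the first sum of \eqref{tel} contributes $O(L\|g\|_2)$.

By Bernstein's inequality, $\|Q_\kappa V^+\|_\infty\lesssim L(\bar M\vartheta_0)^{1/3}$ at level $\vartheta_0$. So the last sum contributes $O\big((\bar M/M)T^{1/2}L(\bar M\vartheta_0)^{1/3}\|g\|_2\big)$. This is $O(L\|g\|_2)$ for some $\vartheta_0$ with $\log(1/\vartheta_0)\lesssim L$, and \eqref{bil} follows.

\medskip\noindent Step 2. \textit{Removal of the time restriction.} Let $\Omega$ be an $a$-set, $\Omega'$ an $a'$-set, and $P\in\{P_M,P_M^2\}$. We claim that
\begin{equation}\label{TT}
\Big\|1_\Omega\int U(t-t')P\,(1_{\Omega'}G)(t')\,dt'\Big\|_{L^2}\lesssim\frac{(2+|\log M|+|\log(aa')|)^5}{aa'}\|G\|_{L^2},
\end{equation}
where the integral is taken over $\R$, over $t'<t$, or over $t'>t$.

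Let $T:=M\min\big(\min(a,a')^{1-p},m^{-2}\big)$, and cut $\R$ into intervals of length $T$. By Lemma \ref{LB}, the kernel of $U(t)P$ satisfies
\[
|\mathcal K(t,x)|\lesssim M^2T^{-1}\langle M(|t|-|x|)\rangle^{-3/2}\qquad\text{for }|t|\ge T .
\]
On each cone $t=t_0\pm|x-x_0|$, the set $\Omega$ has $dx$-measure at most $a^{-2}\min(a^{1-p},m^{-2})$. Foliating by such cones, we find
\[
\sup_{z'}\int_{\Omega\cap\{|t-t'|\ge T\}}|\mathcal K(z-z')|\,dz\lesssim a^{-2},
\]
and similarly for $\Omega'$. Schur's test bounds the total contribution of the pairs of intervals that are neither equal nor adjacent by $C(aa')^{-1}\|G\|_{L^2}$.

On a product of two intervals of length at most $T$, the operator without time ordering factors through $L^2_x$. By \eqref{bil} it has norm $O(L^4/(aa'))$. This handles the adjacent pairs, and the equal pairs when there is no time ordering.

When there is a time ordering, we decompose the remaining triangles into Whitney squares, down to side length about $\min(1,T)$. There are $O(L)$ generations, and each has norm $O(L^4/(aa'))$ by disjointness. The small triangles that are left have norm $O(1)$, since $U$ is unitary. This proves \eqref{TT}.

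\medskip\noindent Step 3. \textit{Conclusion.} By \eqref{TT} and the $TT^*$ argument,
\[
\|U(t)P_Mg\|_{L^2(\Omega)}\lesssim(2+|\log M|+|\log a|)^{5/2}a^{-1}\|g\|_2 .
\]
Now use Duhamel's formula. The contribution of $G$ to the $X$ norm is bounded by \eqref{TT}. All other contributions are bounded by the last estimate, Proposition \ref{Str}, their duals and the Christ-Kiselev lemma. The logarithms are absorbed by the powers $\delta$. Finally, on the support of the symbol of $P_M$, the multipliers $M\langle D\rangle_m^{-1}$ and (for $M>m$) $M^4\Delta^{-2}$ agree with convolutions by kernels of $L^1$ norm $O(1)$. \qed

\section{Proof of the flux bound}\label{Sflux}

\subsection{A conserved tensor}
Extend $v$ outside $J$ by solving \eqref{KGm} from the endpoints of $J$, and extend $\mathcal R$ by zero. Then $E(v(t))\le\varepsilon^2$ for all $t$. Indices are raised with $\eta:=\operatorname{diag}(-1,1,1,1)$. Let
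\[
T^{\mu\nu}:=\partial^\mu v\cdot\partial^\nu v+\tfrac12\eta^{\mu\nu}\Big(|\partial_tv|^2-|\nabla v|^2-m^2|v|^2-\tfrac2{p+1}|v|^{p+1}\Big),
\]
so that $\partial_\mu T^{\mu\nu}=-\mathcal R\cdot\partial^\nu v$. Let
\[
\rho:=k*|v|^2,\qquad\varpi:=k*|v|^{p+1},\qquad\mathfrak q:=\tfrac14\Box\rho+c_p\varpi,\qquad c_p:=\tfrac{p-1}{2(p+1)} .
\]
We call a covector $\zeta$ \emph{causal} if $\zeta_0\ge|(\zeta_1,\zeta_2,\zeta_3)|$.

\begin{lem}\label{LT}
There is a smooth, bounded, symmetric matrix field $\Theta$ on $\R^4$ with the following properties.
\begin{enumerate}
\item[(T1)] $\partial_\mu\Theta^{\mu\nu}=0$, $|\Theta|\lesssim\Theta^{00}$, and $\sup_t\int\Theta^{00}dx\lesssim\varepsilon^2$.
\item[(T2)] $\Theta(\zeta,\zeta')\ge(k*T)(\zeta,\zeta')\ge0$ for causal $\zeta,\zeta'$. In particular, for $|\omega|=1$,
\[
\Theta^{00}-\omega_j\Theta^{0j}\gtrsim k*|\omega\wedge\nabla v|^2+m^2\rho+\varpi .
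\]
\item[(T3)] $\Theta=\Gamma+\mathfrak q\,\eta$, where $\Gamma\ge k*(\partial^\mu v\cdot\partial^\nu v)\ge0$ as matrices, $\Gamma^{00}\le2\Theta^{00}$, and
\begin{equation}\label{trace}
\Gamma^{00}-\Gamma^{11}-\Gamma^{22}-\Gamma^{33}\le\tfrac12\Box\rho+m^2\rho+\varpi .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Let $b:=k*(\mathcal R\cdot v)$ and $\alpha:=C\chi*\big(|b|+\sum_\nu|k*(\mathcal R\cdot\partial_\nu v)|\big)$. By \eqref{boot}, $\|\alpha\|_{L^1}\lesssim\varepsilon^2$. Since $\hat k$ has compact support, $|b|\le\alpha$ if $C$ is large. Also, the vector field $A:=\dv(k*T+\alpha\,\mathrm{Id})$ and each of its derivatives are $O(\alpha)$.

Fix a basis $l_0,\dots,l_3$ of null vectors with time component $1$. Write $A=\sum A_jl_j$ and $A_j^\pm:=C'\alpha\pm\frac12A_j\ge0$. The functions
\[
r_j(z):=\int_0^\infty A_j^-(z-\tau l_j)+A_j^+(z+\tau l_j)\,d\tau\ge0
\]
are smooth and bounded. They satisfy $l_j^\mu\partial_\mu r_j=-A_j$ and $\int r_j\,dx\lesssim\varepsilon^2$. Set
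\[
\Theta:=k*T+\alpha\,\mathrm{Id}+\sum_jr_j\,l_j\otimes l_j .
\]
Each summand is nonnegative on pairs of causal covectors, and (T1) and (T2) follow. The equation for $v$ gives
\[
k*(|\partial_tv|^2-|\nabla v|^2)=\tfrac12\Box\rho+m^2\rho+\varpi-b .
\]
Hence $\Gamma=k*(\partial^\mu v\cdot\partial^\nu v)+(\alpha\,\mathrm{Id}-\frac b2\eta)+\sum r_j\,l_j\otimes l_j$. The left-hand side of \eqref{trace} equals its right-hand side plus $b-2\alpha\le0$. This gives (T3).
\end{proof}

For a constant causal $\zeta$, the current $\Theta^{\mu\nu}\zeta_\nu$ is conserved and lies in the closed forward light cone. The divergence theorem gives the following \emph{monotonicity of flux}. Let $\Sigma$ be a bounded part of a spacelike hyperplane. Let $\Sigma'$ be a spacelike hyperplane that has $\Sigma$ entirely on one side. Then the flux through $\Sigma$ is at most the flux through the part of $\Sigma'$ that is causally related to $\Sigma$.

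\subsection{The proof}
Let $g(x)$ be $t_0+\omega\cdot x$ or $t_0\pm|x-x_0|$. By (T1), (T2) and the divergence theorem,
\[
\int(\Theta^{00}-\partial_jg\,\Theta^{0j})(g(x),x)\,dx\lesssim\varepsilon^2 .
\]
Let $H:=|\omega\wedge\nabla v|^2$ in the first case and $H:=m^2|v|^2+|v|^{p+1}$ in the second. Integrating in $t_0$ and using (T2), we get $\int_{|t-g(x)|\le1}H\,dz\lesssim\varepsilon^2$.

For $t\in J$ the frequencies of $v$ are at most $2$, so $H\lesssim\phi*H$ there. Since $|\nabla g|=1$, the coarea formula gives
\begin{align*}
\int(\phi*H)(g(x),x)\,dx&=\iint H(t,y)\int_{g(x)=t}\phi(x-y)\,dS(x)\,dy\,dt\\
&\lesssim\iint\frac{H(t,y)}{\langle t-g(y)\rangle^2}\,dy\,dt\lesssim\varepsilon^2 .
\end{align*}
Thus $\|1_Jv\|_{\mathcal F}\lesssim\varepsilon^{2/(p+1)}$.

The function $V_K$ is obtained from $v$ by spatial convolutions with measures of mass $O(1)$ and by taking absolute values. So $\|1_JV_K\|_{\mathcal F}\le1$ for small $\varepsilon$. It is real and its frequencies are at most $1$. This proves Proposition \ref{P2}. \qed

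\section{Proof of the counting estimate}

We keep the notation of Section \ref{Sflux}. We may assume that $\{V_K>a\}$ is not empty. Then $K^\theta\le a^2/K\lesssim\varepsilon^2$ by \eqref{amp}, so $K$ is small. Put
\[
h:=\frac{a^2}{K\log^2K},\qquad r_0:=K^{-3/2},\qquad\Lambda:=1+m^2r_0^2,\qquad d_R:=\min\big(R^{-\sigma},(mR)^{-2}\big).
\]
By \eqref{theta},
\begin{equation}\label{hsize}
a\ge K,\qquad K\le K^{3\sigma}\ll h\ll1 .
\end{equation}
For $z=(t,x)$ and a unit vector $n\in\R^4$ let
\[
e_R(z):=\int_{|y-x|\le R}\Theta^{00}(t,y)\,dy,\qquad\mu_R(z,n):=\frac1R\int_{B(z,R/2)}\big(\tr_{n^\perp}\Gamma+\varpi\big).
\]
Here $\tr_{n^\perp}$ is the trace over the Euclidean orthogonal complement of $n$.

Let $\bar v(t,x)$ be the mean of $|v(t)|$ over the ball of center $x$ and radius $1/K$. We call $z\in J\times\R^3$ a \emph{concentration point} if $\bar v(z)\ge c_0a$. We have $V_K\lesssim\phi_K*\bar v$ and $\bar v\lesssim1$. The mass of $\phi_K$ outside the ball of radius $K^{-5/4}$ is $O(K^{24})$. So, for a small constant $c_0$, every point of $\{V_K>a\}$ is within distance $K^{-5/4}$ of a concentration point.

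\subsection{Lemmas \ref{L1}, \ref{L2}, and \ref{L3}}
The first lemma provides the almost convex potential.

\begin{lem}\label{L1}
There is a function $\Phi$ on $\R^4$ with
\begin{equation}\label{zyg}
|\Phi(z+y)+\Phi(z-y)-2\Phi(z)|\lesssim\varepsilon^2|y|
\end{equation}
such that $\Phi_R:=\chi_R*\Phi$ satisfies, for $R\ge1$, $|n|=1$ and $|z'-z|\le2R$,
\begin{equation}\label{hess}
R\,\partial_n^2\Phi_R(z')\ge c\,\mu_R(z,n)-Cd_R .
\end{equation}
\end{lem}

The second lemma turns it into a bound on a number of points.

\begin{lem}\label{L2}
There is a constant $C_*$ with the following property. Let $R\ge1$ and $\mu_2\ge\mu_1\ge C_*d_R^{1/2}$. Let $\mathcal Z$ be an $R/100$-separated set. Assume that for each $z\in\mathcal Z$ we have $\mu_R(z,n)\ge\mu_1$ for all unit $n$, and $\mu_R(z,n)\ge\mu_2$ when $n_0=0$. Then $\#\mathcal Z\lesssim\varepsilon^8\mu_1^{-1}\mu_2^{-3}$.
\end{lem}

The third lemma says that a concentration point is visible at all large scales.

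\begin{lem}\label{L3}
Let $z$ be a concentration point, $R\ge100r_0$, $|n|=1$ and $\tilde\mu:=\mu_R(z,n)+d_R$. Then $e_R(z)\gtrsim h$, and
\begin{enumerate}
\item[(a)] if $n_0=0$, then $\tilde\mu\gtrsim e_{R/8}(z)$;
\item[(b)] if $mR\le1$, then $\tilde\mu\gtrsim h$;
\item[(c)] if $R\ge r_0/h$, then $\tilde\mu\gtrsim h^2/(\Lambda^2e_R(z))$.
\end{enumerate}
\end{lem}

\subsection{The proof}
We have $K^2(u_K^*)^2\lesssim\phi_K*T^{00}$; for $K=m$ this uses the mass term in $T^{00}$. Let $z$ be a concentration point and $R\ge100r_0$. By (T2), the monotonicity of flux and $e_R(z)\gtrsim h\ge K$,
\begin{equation}\label{one}
K^2\int_{B(z,R/50)}(u_K^*)^2\lesssim\int_{B(z,R/4)}T^{00}+R(KR)^{-97}\lesssim R\,e_R(z).
\end{equation}
We will assign a radius $R\ge100r_0$ to each concentration point, using $O(|\log K|)$ different radii. Let $\mathcal Z_R$ be a maximal $R/100$-separated subset of the points with radius $R$. The balls $B(z,R/50)$ with $z\in\mathcal Z_R$, taken over all $R$, cover $\{V_K>a\}$. We will show that
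\begin{equation}\label{goal}
\sum_{z\in\mathcal Z_R}R\,e_R(z)\lesssim\varepsilon^8K^{-6}h^{-4}.
\end{equation}
With \eqref{one}, this bounds the square of the norm in Proposition \ref{P3} by $C\varepsilon^8K^{-4}a^{-8}|\log K|^9$, as required.

\medskip\noindent Case 1: $m\le K^6$. Take $R:=K^{-6}$ for every point. By \eqref{hsize}, $d_R^{1/2}\le K^{3\sigma}\ll h$. By Lemma \ref{L3}(b) we can apply Lemma \ref{L2} with $\mu_1=\mu_2\sim h$. Since $e_R\lesssim1$, we get \eqref{goal}.

\medskip\noindent Case 2: $K^6<m\le K$. Let $R_0:=C_0\Lambda^2/m$ with a large constant $C_0$. Note that $R_0\ge C_0r_0$. Assign to $z$ the smallest $R=8^jR_0$, $j\ge0$, such that
\[
e_R(z)\le e:=h^2R/R_0 .
\]
Since $e_{R_0}(z)\gtrsim h\gg h^2$, we have $j\ge1$. By minimality, $e_{R/8}(z)>e/8$. Thus $h\lesssim e\lesssim1$. It follows that $j\lesssim|\log K|$ and $R\ge r_0/h$. Moreover
\[
e\gtrsim\frac{h^2}{\Lambda^2e}=\frac{C_0}{mR}\ge C_0d_R^{1/2}.
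\]
By Lemma \ref{L3}(a) and (c), we can apply Lemma \ref{L2} with $\mu_1\sim h^2/(\Lambda^2e)$ and $\mu_2\sim e$. The left-hand side of \eqref{goal} is therefore
\[
\lesssim\frac{\varepsilon^8\Lambda^2}{h^2e^2}\cdot\frac{R_0e^2}{h^2}\lesssim\frac{\varepsilon^8\Lambda^4}{m\,h^4}.
\]
Finally, $\Lambda^4/m\lesssim m^{-1}+m^7K^{-12}\lesssim K^{-6}$. \qed

\subsection{Proof of Lemma \ref{L1}}
Let $\tr$ denote the Euclidean trace, and define
\[
\Phi(z):=\frac12\int_{\R^4}\Big[\log|z-z'|-1_{|z'|>1}\Big(\log|z'|-\frac{z\cdot z'}{|z'|^2}\Big)\Big]\tr\Theta(z')\,dz' .
\]
The integral converges by (T1). The function $z\mapsto\log(|z+y||z-y|/|z|^2)$ has logarithmic singularities and is $O(|y|^2/|z|^2)$ for $|z|\ge2|y|$. So its $L^1_tL^\infty_x$ norm is $O(|y|)$, and \eqref{zyg} follows from (T1).

\medskip\noindent Step 1. \textit{A formula for the Hessian.} Let $\mathsf K(y)$ be the nonnegative matrix with quadratic form $\zeta\mapsto|y\wedge n\wedge\zeta|^2/|y|^4$. Expanding the Gram determinant gives
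\[
\frac{|y\wedge n\wedge\zeta|^2}{|y|^4}=\frac12\big(\partial_n^2\log|y|\big)|\zeta|^2+\zeta\cdot\nabla_y\Big(\frac{\frac12\,y\cdot\zeta-(y\cdot n)(n\cdot\zeta)}{|y|^2}\Big).
\]
The last term is the symmetric gradient of a vector field homogeneous of degree $-1$. By (T1), it integrates to zero against translates of $\Theta$. Denote convolution with $\chi_R$ by a subscript $R$. By (T3),
\begin{equation}\label{form}
\partial_n^2\Phi_R(z')=\int\Big[\tr(\mathsf K\Gamma_R)+c_p\lambda\varpi_R+\tfrac14\lambda\,\Box\rho_R\Big]dy .
\end{equation}
Here $\Gamma_R,\varpi_R,\rho_R$ are evaluated at $z'-y$ and, with $y=(y_0,\vec y)$ and $n=(n_0,\vec n)$,
\[
\lambda(y):=\tr(\mathsf K(y)\eta)=\frac{2\,|y_0\vec n-n_0\vec y|^2}{|y|^4}\ge0 .
\]

By symmetry, $\int_{|y|\le R}\mathsf K$ is $cR^2$ times the projection onto $n^\perp$. Hence also $\int_{|y|\le R}\lambda\sim R^2$. Since $\chi_R\gtrsim R^{-4}$ on $B(0,4R)$,
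\[
\int\Big[\tr(\mathsf K\Gamma_R)+\tfrac12c_p\lambda\varpi_R\Big]dy\gtrsim R^{-1}\mu_R(z,n).
\]
It remains to prove that
\begin{equation}\label{abs}
\int\lambda\,\big(\Box\rho_R+2c_p\varpi_R\big)\,dy\ge-Cd_R/R .
\end{equation}

\medskip\noindent Step 2. \textit{Proof of \eqref{abs}.} By the choice of $\chi$, we have $|\nabla^j\rho_R|\lesssim R^{-j}\rho_R$ for $j\le2$. Also $\rho_R$ and $\varpi_R$ vary by bounded factors on balls of radius $2R$. Integrating by parts in the region $|y|\ge R$ with a smooth cutoff, we get
\begin{equation}\label{ibp}
\int\lambda\,\Box\rho_R\,dy\ge-C\rho_R(z')-\int_{|y|\ge R}(\Box\lambda)_-\,\rho_R\,dy .
\end{equation}
Since $|\Box\lambda|\lesssim|y|^{-4}$ and $\int\rho\,dx\lesssim m^{-2}$, the right-hand side is $O(m^{-2}R^{-3})$. This gives \eqref{abs} when $d_R=(mR)^{-2}$.

For the other case, Jensen's inequality gives $\rho_R\le\varpi_R^{2/(p+1)}$. We also have $R^2\varpi_R(z')\lesssim\int\lambda\varpi_R$. By Young's inequality, the right-hand side of \eqref{ibp} is at least
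\[
-2c_p\int\lambda\varpi_R\,dy-CR^{-\frac4{p-1}}-C\int_{|y|\ge R}(\Box\lambda)_-^{\frac{p+1}{p-1}}\lambda^{-\frac2{p-1}}\,dy .
\]
The last integrand is homogeneous of degree $-4-\frac4{p-1}$, and $\frac4{p-1}=1+\sigma$. So it suffices to bound its integral over $1\le|y|\le2$ uniformly in $n$.

If $|n_0|\ge\frac14$, this holds because $|\vec y|^{-4/(p-1)}$ is locally integrable on $\R^3$. If $|n_0|\le\frac14$, we compute on this annulus
\[
\Box\lambda=(4-16n_0^2)|y|^{-4}+O(\lambda^{1/2}).
\]
So $\lambda\gtrsim1$ wherever $\Box\lambda<0$, and the integrand is bounded. \qed

\subsection{Proof of Lemma \ref{L2}}
Let $\mathcal U$ be the disjoint union of the open balls $B(z,R/200)$, $z\in\mathcal Z$.

\medskip\noindent Step 1. \textit{Supporting planes.} We claim that
\begin{equation}\label{supp}
\Phi_R(z'+y)>\Phi_R(z')+\nabla\Phi_R(z')\cdot y\qquad\text{for all }z'\in\mathcal U,\ y\ne0 .
\end{equation}
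Fix a unit vector $n$. For $j\ge0$ let $R_j:=2^jR$, $\beta_j:=d_{R_j}^{1/2}$, $\ell_j:=R_j/\beta_j$, and
\[
D_j(\ell):=\ell^{-1}\big(\Phi_{R_j}(z'+\ell n)-\Phi_{R_j}(z')\big).
\]
The numbers $\beta_j$ decay geometrically, and $2\le\ell_{j+1}/\ell_j\le4$. By \eqref{hess}, $\partial_n^2\Phi_{R_j}\ge-C\beta_j/\ell_j$ everywhere. Moreover $\partial_n^2\Phi_R\gtrsim\mu_1/R$ on $B(z',R)$ if $C_*$ is large. Taylor's formula shows that $D_0(\ell)-\partial_n\Phi_R(z')$ is positive for $0<\ell\le R$, and is at least $c\mu_1-C\beta_0$ for $R\le\ell\le\ell_0$.

Now let $j\ge1$ and $\ell_{j-1}\le\ell\le\ell_j$. The lower bound on $\partial_n^2\Phi_{R_j}$ gives $D_j(\ell)\ge D_j(\ell_{j-1})-C\beta_j$. Since $\chi$ is even, \eqref{zyg} gives $|\Phi_{R_j}-\Phi_R|\lesssim R_j$. So $|D_j-D_0|\lesssim\beta_j$ on $[\ell_{j-1},\ell_j]$, and
\[
D_0(\ell)\ge D_0(\ell_{j-1})-C\beta_j .
\]
Summing in $j$, we get $D_0(\ell)-\partial_n\Phi_R(z')\ge c\mu_1-C\beta_0$ for all $\ell\ge R$. This is positive if $C_*$ is large, and \eqref{supp} follows.

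\medskip\noindent Step 2. \textit{The image of the gradient.} By \eqref{supp}, $\nabla\Phi_R$ is injective on $\mathcal U$. Let $z_1,z_2\in\mathcal U$. Bound $\Phi_R(z_1+y)$ from below by the plane at $z_2$, and $\Phi_R(z_1-y)$ by the plane at $z_1$. Since $\Phi_R$ also satisfies \eqref{zyg},
\[
\big(\nabla\Phi_R(z_2)-\nabla\Phi_R(z_1)\big)\cdot y\le C\varepsilon^2|y|+C(z_1,z_2).
\]
Letting $|y|\to\infty$, we see that $\nabla\Phi_R(\mathcal U)$ has diameter $O(\varepsilon^2)$.

On $\mathcal U$, by \eqref{hess} and the min-max principle, all eigenvalues of $\nabla^2\Phi_R$ are $\gtrsim\mu_1/R$, and three of them are $\gtrsim\mu_2/R$. The change of variables formula gives
\[
\mu_1\mu_2^3\,\#\mathcal Z\lesssim\int_{\mathcal U}\det\nabla^2\Phi_R=|\nabla\Phi_R(\mathcal U)|\lesssim\varepsilon^8 .
\]
This proves the lemma. \qed

\subsection{Proof of Lemma \ref{L3}}
Translate so that $z=0$. Write $e:=e_R(0)$ and $\mu:=\mu_R(0,n)$.

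\medskip\noindent Step 1. \textit{The momentum near $z$ is not null.} For $|\omega|=1$ let $\mathcal C_\omega:=\{|\omega\cdot x|\le2/K,\ |\omega\wedge x|\le2r_0\}$. We claim that
\begin{equation}\label{null}
\int_{\mathcal C_\omega}(\Theta^{00}-\beta\,\omega_j\Theta^{0j})(0,x)\,dx\gtrsim h\qquad\text{for }0\le\beta\le1 .
\end{equation}
Since $|\omega_j\Theta^{0j}|\le\Theta^{00}$, it suffices to take $\beta=1$. By (T2), it is then enough to prove that, for $|t|\le1$,
\[
H(t):=\int_{|\omega\cdot x|\le1/K,\ |\omega\wedge x|\le r_0}|\omega\wedge\nabla v|^2+|v|^{p+1}\,dx\gtrsim h .
\]

Let $\mathfrak m(r)$ be the mean of $|v(t)|$ over $\{|\omega\cdot x|\le1/K,\ |\omega\wedge x|\le r\}$. Since $|\partial_t\bar v|\lesssim K^{3/2}\ll a$, we have $\mathfrak m(1/K)\gtrsim a$. Poincar\'e's inequality on discs gives $|\mathfrak m(r')-\mathfrak m(r)|\lesssim(KH)^{1/2}$ for $r\le r'\le\min(2r,r_0)$.

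So either $a\lesssim|\log K|(KH)^{1/2}$, which is the claim, or $\mathfrak m(r_0)\gtrsim a$. In the second case $H\gtrsim a^{p+1}K^{-4}\ge a^2/K$. Here we used $a^{p-1}\ge K^3$, which holds because $(1+\theta)(p-1)<14-2p<6$. This proves \eqref{null}. In particular, $e\gtrsim h$.

\medskip\noindent Step 2. \textit{Proof of (a) and (b).} Let $\Psi$ be a smooth cutoff at scale $R$, equal to $1$ on $B(0,R/3)$ and supported in $B(0,R/2)$. Write $[f]:=R^{-1}\int\Psi f\,dz$. By the monotonicity of flux,
\begin{equation}\label{avg}
e_{R/8}(0)\lesssim[\Theta^{00}]\lesssim e,\qquad[\Theta^{00}-\beta\,\omega_j\Theta^{0j}]\gtrsim h .
\end{equation}
We have $\int\rho\,dx\lesssim m^{-2}$ and $R^{-2}\rho\le\varpi+R^{-2(p+1)/(p-1)}$. Therefore
\begin{equation}\label{box}
|[\Box\rho]|\lesssim R^{-3}\int_{B(0,R/2)}\rho\lesssim\tilde\mu .
\end{equation}
In particular $|[\mathfrak q]|\lesssim\tilde\mu$. If $n_0=0$, then $\Theta^{00}=\Gamma^{00}-\mathfrak q\le\tr_{n^\perp}\Gamma-\mathfrak q$, and (a) follows.

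In general, after a rotation and a change of sign, $n=(n_0,n_1,0,0)$ with $n_0,n_1\ge0$. Let $\zeta:=(-n_1,n_0,0,0)$, so that $\tr_{n^\perp}\Gamma=\Gamma(\zeta,\zeta)+\Gamma^{22}+\Gamma^{33}$. A direct computation gives
\begin{align}
\Theta^{00}-2n_0n_1\Theta^{01}+\mathfrak q&=\Gamma(\zeta,\zeta)+n_0^2(\Gamma^{00}-\Gamma^{11})\label{id1}\\
&=(n_0^2-n_1^2)\Gamma^{00}-2n_1\Gamma(\zeta,dt).\label{id2}
\end{align}
By \eqref{avg}, \eqref{box}, \eqref{id1} and \eqref{trace}, we get $h\lesssim(1+m^2R^2)\tilde\mu$. This proves (b).

\medskip\noindent Step 3. \textit{Reduction of (c) to timelike directions.} By \eqref{id2} and the Cauchy-Schwarz inequality for $\Gamma$,
\[
h\lesssim(n_0^2-n_1^2)_+\,e+(e\mu)^{1/2}+\tilde\mu .
\]
This gives (c) if $n_0^2-n_1^2\le c_1h/e$ for a small constant $c_1$. Otherwise let $\beta:=n_1/n_0<1$ and $\gamma:=(1-\beta^2)^{-1/2}$. Then
\begin{equation}\label{gam}
\gamma^2\lesssim e/h\lesssim1/h\le1/K .
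\end{equation}

We pass to the Lorentz coordinates $\tau=\gamma(t-\beta x_1)$, $y=(\gamma(x_1-\beta t),x_2,x_3)$. The volume element is unchanged. The conservation law, the decomposition and the lower bound in (T3), and \eqref{trace} all keep their form. Let $S:=\sum_j\Gamma(dy_j,dy_j)$. Since $dy_1=\gamma\zeta/n_0$ and $d\tau=\gamma^{-1}dt-\beta\,dy_1$,
\begin{equation}\label{boost}
S\lesssim\gamma^2\tr_{n^\perp}\Gamma,\qquad\Gamma^{\tau\tau}\lesssim S+\gamma^{-2}\Theta^{00}.
\end{equation}
Let $\mathcal Q_r:=\{|\tau|\le r,\ |y|\le r\}$. Put $R':=R/(10\gamma)$ and $r:=C_1r_0$, with a large constant $C_1$. Then $\mathcal Q_{R'}\subset B(0,R/2)$. Also $R'\gtrsim r_0h^{-1/2}\gg r$.

\medskip\noindent Step 4. \textit{A local Morawetz estimate.} We use the classical multiplier of \cite{Mor} in the new coordinates. Let $\mathfrak a(y):=(r^2+|y|^2)^{1/2}$, so that
\[
\nabla^2\mathfrak a\ge r^2\mathfrak a^{-3}\,\mathrm{Id},\qquad\Delta\mathfrak a\ge2/\mathfrak a,\qquad-\Delta^2\mathfrak a=15r^4\mathfrak a^{-7}.
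\]
Let $\Psi':=\psi(2\tau/R')\psi(2y/R')$ and $\Xi:=\Psi'\nabla_y\mathfrak a$. Testing the conservation law against $\Xi$ gives
\[
0=\int\Psi'\,\partial_{ij}\mathfrak a\,\Gamma^{ij}+\partial_\nu\Psi'\,\partial_j\mathfrak a\,\Gamma^{\nu j}+c_p\varpi\dv\Xi+\tfrac14\rho\,\Box\dv\Xi .
\]
On $\mathcal Q_{R'}$ we have
\[
\dv\Xi=\Psi'\Delta\mathfrak a+O(1/R'),\qquad\Box\dv\Xi=-\Psi'\Delta^2\mathfrak a+O(R'^{-2}|y|^{-1}).
\]
By (T3), $|\nabla_y\rho|\le2(\rho S)^{1/2}$. Hardy's inequality on the ball $|y|\le R'$ then gives
\[
\int\frac\rho{|y|}\,dy\lesssim\int|\nabla_y\rho|+\frac\rho{R'}\,dy\lesssim\int R'S+\frac\rho{R'}\,dy .
\]
Therefore, by \eqref{boost} and \eqref{box},
\begin{align}
\mathcal M:=\frac1r\int_{\mathcal Q_r}S+\varpi+\frac\rho{r^2}&\lesssim\frac1{R'}\int_{\mathcal Q_{R'}}S+(S\,\Gamma^{\tau\tau})^{1/2}+\varpi+\frac\rho{R'^2}\notag\\
&\lesssim\gamma^3\tilde\mu+\gamma(e\mu)^{1/2}.\label{mor}
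\end{align}

We now bound $\mathcal M$ from below. By \eqref{gam}, $\gamma/K\lesssim r_0$. So $\{0\}\times\mathcal C_{e_1}\subset\mathcal Q_{r/100}$ if $C_1$ is large. By \eqref{null}, the flux of the current $\Theta(\cdot,d\tau)$ through this set is $\gtrsim\gamma h$. By the monotonicity of flux,
\[
\int_{|y|\le r/2}\Theta^{\tau\tau}dy\gtrsim\gamma h\qquad\text{for }r/8\le\tau\le r/4 .
\]
On the other hand, \eqref{trace} gives $0\le\Theta^{\tau\tau}\le S+\frac14\Box\rho+m^2\rho+\varpi$. Integrating against a cutoff to $\mathcal Q_r$, we obtain $\gamma h\lesssim\Lambda\mathcal M$. With \eqref{mor} and \eqref{gam}, this gives
\[
h/\Lambda\lesssim(e/h)\tilde\mu+(e\mu)^{1/2},
\]
and (c) follows. \qed

\section{Proof of the long-time Strichartz estimate}

Let
\[
\mathcal Y:=\sum_{m\le K\le1}K^{4-\delta}\|G_K\|_Y .
\]
Split spacetime into the sets $\{a<V_K\le2a\}$, with $a$ dyadic. By Proposition \ref{P2} and \eqref{amp},
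\begin{equation}\label{GK}
\|G_K\|_Y\lesssim\sum_{a\lesssim\varepsilon}a^{p-2-\delta}\|u_K^*\|_{L^2(\{V_K>a\})}.
\end{equation}
In particular $\mathcal Y<\infty$, since $J$ is bounded and $m>0$.

\medskip\noindent Step 1. \textit{The terms that contain $w$.} Write $F(u)-F(v)=H_1+H_2$, with $|H_1|\lesssim V_1^{p-1}|w|$ and $|H_2|\lesssim|w|^p$. The same splitting, H\"older's inequality and \eqref{boot} give
\begin{equation}\label{H12}
\|H_1\|_Y\lesssim\sum_{a\lesssim\varepsilon}a^{p-3-2\delta}\|w\|_X\lesssim\varepsilon^2,\qquad\|H_2\|_{\mathcal N^{s_c}}+\|H_2\|_{L^1_{t,x}}\lesssim\varepsilon^p .
\end{equation}

\medskip\noindent Step 2. \textit{Low frequencies.} For $m<M\le1$ write
\[
P_MF(v)=P_M\Delta^{-2}\big(\Delta^2F(u_{\le M})\big)+P_M\big(F(v)-F(u_{\le M})\big).
\]
By Lemma \ref{LA}, both $M^{-4}\Delta^2F(u_{\le M})$ and $F(v)-F(u_{\le M})$ have $Y$ norm $O(M^{\delta-4}\mathcal Y)$. For $M=m$ the same is true of $F(v)$ itself. Also $\|\mathbf u_M(0)\|_2\lesssim\varepsilon/M$. Proposition \ref{P1} and \eqref{H12} give
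\begin{equation}\label{low}
\|u\|_{Z_M}\lesssim M^{-5}(\varepsilon+\mathcal Y),\qquad m\le M\le1 .
\end{equation}

Consider the terms of \eqref{GK} with $a^2<K^{1+\theta}$. We use $\|u_K^*\|_{L^2(\{V_K>a\})}\lesssim a^{-1-\delta}\|u\|_{Z_K}$. By \eqref{delta}, these terms add up to
\[
\lesssim\min\big(\varepsilon,K^{\frac{1+\theta}2}\big)^{p-3-2\delta}\|u\|_{Z_K}\lesssim\varepsilon^\delta K^{1+2\delta}\cdot K^{-5}(\varepsilon+\mathcal Y).
\]
For the other terms we have $a\ge K$, and we use Proposition \ref{P3}. They add up to
\[
\lesssim\varepsilon^4K^{-2}\log^5(2/K)\sum_{a\ge K}a^{p-6-\delta}\lesssim\varepsilon^4K^{p-8-\delta}\log^5(2/K).
\]
Multiply by $K^{4-\delta}$ and sum in $K$. Since $p-4-2\delta>0$, we get
\[
\mathcal Y\lesssim\varepsilon^\delta(\varepsilon+\mathcal Y)+\varepsilon^4 .
\]
Thus $\mathcal Y\lesssim\varepsilon^{1+\delta}$. By \eqref{low}, this gives the bound on $\|u\|_{Z_M}$ for $M\le1$. By Lemma \ref{LA}, it also gives $\|\Delta^2F(v)\|_Y\lesssim\varepsilon^{1+\delta}$.

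\medskip\noindent Step 3. \textit{High frequencies.} For $M>1$ we have
\[
P_MF(u)=P_M\big(\Delta^{-2}\Delta^2F(v)+H_1+H_2\big).
\]
Proposition \ref{P1} gives $\|u\|_{Z_M}\lesssim M^{\delta-s_c}(\varepsilon_0+\varepsilon^{1+\delta})$. Note that $s_c-\delta>\frac32-\frac4p>\frac12$. So we have the stated bound on $\|u\|_{Z_M}$, and we can sum in $M$ to bound the norms of $w$ in $X$, $L^\infty_tL^2_x$ and $L^p_{t,x}$.

The other two pairs in $\mathcal A$ have regularity $s_c$. For them, Proposition \ref{Str} bounds the contributions of $w[0]$ and $H_2$ by $C(\varepsilon_0+\varepsilon^p)$. By Proposition \ref{P1}, the contributions of $F(v)$ and $H_1$ are
\[
\lesssim\sum_{M>1}M^{s_c-1+\delta}\varepsilon^{1+\delta}\lesssim\varepsilon^{1+\delta}.
\]
This proves Proposition \ref{P4}. \qed

\section{Proof of the almost conservation law}

Let $\Pi:=P_{\le1/64}$. Inserting $\Pi$ changes neither a convolution with $k$ nor an integral over $\R^3$. Let $f$ be $v$ or $\partial_\nu v$. Then $\|f\|_\infty\lesssim\varepsilon$ on $J$, and
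\[
\mathcal R\cdot f=P_{>1}F(u)\cdot f-\big(F(u)-F(v)-F'(v)w\big)\cdot f-(F'(v)w)\cdot f .
\]
We apply $\Pi$ to the three terms. All norms are taken on $J\times\R^3$.

\medskip\noindent Step 1. \textit{The first term.} Let $f':=P_{>1/8}f$. Comparing Fourier supports, we find
\[
\Pi\big(P_{>1}F(u)\cdot f\big)=\Pi\big((P_{\le4}-P_{\le1})F(u)\cdot f'\big).
\]
By Proposition \ref{P4}, $\|f'\|_X+\|f'\|_\infty\lesssim\varepsilon$. The other factor is a sum of convolutions of $\Delta^2F(v)$, $H_1$ and $H_2$ with fixed $L^1$ kernels. By Proposition \ref{P4} and \eqref{H12}, this term is $O(\varepsilon^{2+\delta})$ in $L^1$.

\medskip\noindent Step 2. \textit{The second term.} It is $O(\varepsilon V_1^{p-2}|w|^2+\varepsilon|w|^p)$ pointwise. Its $L^1$ norm is therefore
\[
\lesssim\varepsilon\sum_{a\lesssim\varepsilon}a^{p-4-2\delta}\|w\|_X^2+\varepsilon^{p+1}\lesssim\varepsilon^3 .
\]

\medskip\noindent Step 3. \textit{The third term.} The matrix $F'(v)$ is symmetric, and $F'(v)v=pF(v)$. Let $\mathfrak b:=\Pi(F(v)\cdot w)$. Then $\Pi((F'(v)w)\cdot f)$ equals $p\,\mathfrak b$ if $f=v$. It equals $\partial_\nu\mathfrak b-\Pi(F(v)\cdot\partial_\nu w)$ if $f=\partial_\nu v$.

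Expand $w=\sum_{M>1}u_M$. In the product with $u_M$, only the frequencies of $F(v)$ of size about $M$ contribute. By Proposition \ref{P4},
\[
\|\mathfrak b\|_{L^1}+\|\Pi(F(v)\cdot\partial_\nu w)\|_{L^1}\lesssim\sum_{M>1}M^{-3}\|\Delta^2F(v)\|_Y\|u\|_{Z_M}\lesssim\varepsilon^{2+\delta}.
\]
Also $\|\mathfrak b(t)\|_{L^1_x}\lesssim\|v(t)\|_{2p}^p\|w(t)\|_2\lesssim\varepsilon^{p+1}$. Moving the derivative onto $k$, we obtain
\[
\|k*(1_J\partial_\nu\mathfrak b)\|_{L^1}\lesssim\|\mathfrak b\|_{L^1}+\|\mathfrak b\|_{L^\infty_tL^1_x}\lesssim\varepsilon^{2+\delta}.
\]

The three steps give the bound on $\mathcal I(J)$. Since $\frac d{dt}E(v)=\int\mathcal R\cdot\partial_tv\,dx$, they also give the bound on the variation of $E(v)$. This proves Proposition \ref{P5}. \qed

\section{Appendix A: Pointwise estimates for the nonlinearity}

\begin{lem}\label{LA}
For $m\le M\le1$ we have
\[
|F(u_{\le M})-F(u_{\le M/2})|\lesssim G_M,\qquad|\Delta^2F(u_{\le M})|\lesssim M^\delta\sum_{m\le K\le M}K^{4-\delta}G_K .
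\]
\end{lem}

\begin{proof}
By frequency localization, for $0\le j\le4$,
\[
|\nabla^ju_{\le K}|+|\nabla^ju_{\le K/2}|\lesssim K^jV_K,\qquad|\nabla^ju_K|\lesssim K^ju_K^*,\qquad u_K^*\le V_K .
\]
The first estimate follows.

Since $p>4$, $F$ is $C^4$. So $\Delta^2F(u_{\le M})$ is a sum of terms
\[
F^{(j)}(u_{\le M})[\partial^{\alpha_1}u_{\le M},\dots,\partial^{\alpha_j}u_{\le M}],\qquad1\le j\le4,\quad\textstyle\sum_i|\alpha_i|=4 .
\]
Telescope the product of the derivatives in the frequency cutoff. Such a term is then bounded by
\[
C\sum_{K\le M}K^4|u_{\le M}|^{p-j}V_K^{j-1}u_K^* .
\]
For each $K$,
\[
|u_{\le M}|\lesssim\log(2M/K)\max\Big(V_K,\ \max_{K<K'\le M}|u_{K'}|\Big).
\]
If the maximum is $V_K$, the summand is $O(K^4\log^p(2M/K)\,G_K)$. If it is $|u_{K'}|$, the summand is $O(K^4\log^p(2M/K)\,|u_{K'}|^p)$, and $|u_{K'}|^p\lesssim G_{K'}$. It remains to note that $\sum_{K\le K'}K^4\log^p(2M/K)\lesssim M^\delta K'^{\,4-\delta}$.
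\end{proof}

\section{Appendix B: A kernel estimate}

\begin{lem}\label{LB}
Let $P\in\{P_M,P_M^2\}$. The kernel of $e^{it\langle D\rangle_m}P$ satisfies
\[
|\mathcal K(t,x)|\lesssim M^2\max\big(|t|^{-1},m^2/M\big)\,\langle M(|t|-|x|)\rangle^{-3/2}.
\]
\end{lem}

\begin{proof}
By scaling we may take $M=1$ and $m\le1$. If $|t|\le1$ or $|x|\ge2|t|$, integration by parts gives $|\mathcal K|\lesssim\langle x\rangle^{-10}$, which is enough. So let $|t|\ge1$ and $|x|\le2|t|$.

For the lowest block we have $m=1$, and stationary phase gives $|\mathcal K|\lesssim|t|^{-3/2}$. For the other blocks the symbol is supported in $\frac12\le|\xi|\le2$, where the group speed is at least $\frac13$. So $|\mathcal K|\lesssim|t|^{-10}$ for $|x|\le|t|/4$. For $|x|\sim|t|$, polar coordinates give
\[
\mathcal K(t,x)=\frac1{|x|}\sum_\pm\int_{1/2}^2e^{i(t\sqrt{m^2+r^2}\pm r|x|)}b_\pm(r)\,dr
\]
with fixed bump functions $b_\pm$. The derivative of the phase is $t\pm|x|+O(m^2|t|)$. Its second derivative has size $m^2|t|$, and its higher derivatives are $O(m^2|t|)$.

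If $||t|-|x||\ge C\langle m^2t\rangle$, two integrations by parts give $|\mathcal K|\lesssim|t|^{-1}\langle|t|-|x|\rangle^{-2}$. Otherwise van der Corput's lemma gives
\[
|\mathcal K|\lesssim|t|^{-1}\langle m^2t\rangle^{-1/2}\lesssim\max(|t|^{-1},m^2)\langle m^2t\rangle^{-3/2},
\]
which is again enough.
\end{proof}

\end{document}
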